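\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
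\DeclareMathOperator{\Frob}{Frob}

\begin{document}

\title{The Zeros of Goss $L$-functions at Every Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Goss $L$-functions, Riemann hypothesis, Newton polygons, non-ordinary curves, Nottingham group}
\subjclass[2020]{Primary 11M38, 11G09}

\begin{abstract}
Let $X$ be a curve over $\F_p$ with a rational point at infinity. We prove a Riemann--von Mangoldt formula with bounded error for the Goss zeta function of $X$, for all its abelian $L$-functions, and for all its Artin $L$-functions that are totally split at infinity. The formula holds at every $p$-adic exponent and requires no ordinarity hypothesis. It yields Goss's Riemann hypothesis in a bounded form: at each exponent, the number of zeros on a circle and the degrees of the zeros are bounded. The proof writes the whole $L$-function as a homogeneous form in one universal vector, and bounds such forms from below by varying the uniformizer at infinity.
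\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and Context}
Over number fields, the Mellin transform of a modular form gives control of an $L$-function at all of its arguments, and the study of the zeros starts there. In characteristic $p$, Gezmi\c{s} and Green \cite{GG26} recently expressed a special value of a Goss $L$-function as an algebraic Mellin transform of a rigid analytic trivialization. They stress that their formulas reach values, and not yet the functions themselves. We give here a formula for an entire Goss $L$-function of Galois type, and we apply it to the Riemann hypothesis for these functions.

A Goss $L$-function is a family of entire power series in a variable $T$, indexed by an exponent $y\in\Z_p$. For the zeta function of the affine line, each circle $|T|=c$ carries at most one zero. This was proved by Wan \cite{Wan96} over $\F_p$ (see also \cite{DV96}) and by Sheats \cite{She98} over all finite fields. Goss \cite[Conj.~5]{Gos00} conjectured that in general, for every $y$, all large circles carry at most one zero. The statement has to be adjusted when the infinite place is not rational. B\"ockle \cite{Boc13} settled the case of one supersingular elliptic curve over $\F_2$. Kramer-Miller and Upton \cite[Thm.~1.5]{KMU23} determined the Newton polygons of the zeta functions of all \emph{ordinary} curves, and left the non-ordinary case open \cite[Rem.~1.6]{KMU23}.

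The standard method is to find a single dominant term in each coefficient of the power series. On a curve of positive genus this term contains the Hasse--Witt determinant, so it is lost when the curve is not ordinary. The same loss occurs for Dirichlet characters of $\F_p[\theta]$. One must then exclude cancellation of unbounded depth, which would remove more and more zeros or gather them on a few circles. We exclude it for every exponent, without locating any dominant term.

\subsection{Precise Description of Results}
Let $X$ be a smooth projective geometrically connected curve over $\F_p$, with function field $K$, and let $\infty\in X(\F_p)$. Let $A$ be the ring of functions regular away from $\infty$. Fix a uniformizer $\pi$ of $K_\infty$, so that $K_\infty=\F_p((\pi))$. We write $\ord$ for the valuation of $\C_\infty$ with $\ord\pi=1$. For $a\in K_\infty^\times$, let $\langle a\rangle$ be the $1$-unit with $a\in\F_p^\times\pi^{\Z}\langle a\rangle$. If $\fa$ is a non-zero ideal of $A$ and $\fa^n=(a)$, then $\langle\fa\rangle$ is the unique $1$-unit of $\C_\infty$ whose $n$-th power is $\langle a\rangle$.

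Let $\rho:\Gal(K^{\mathrm{sep}}/K)\to\GL_r(\overline{\F}_p)$ be a continuous representation with finite image. Let $S$ be a finite set of places containing $\infty$ and the ramified places. For $y=\sum_{i\ge0}y_ip^i\in\Z_p$, with digits $0\le y_i<p$, put
\[
L(\rho,T,y):=\prod_{\fp\notin S}\det\bigl(1-\rho(\Frob_\fp)\langle\fp\rangle^yT^{\deg\fp}\bigr)^{-1}.
\]
This entire function of $T$ is Goss's $L$-function at $s=(T^{-1},-y)$; see \cite[Ch.~8]{Gos96}. Changing $S$ affects only finitely many zeros, all on $|T|=1$. Let $N(\rho,y;R)$ be the number of zeros with $-\ord T\le R$, counted with multiplicity. Our main result is the following.

\begin{theorem}\label{T:main}
Suppose that the decomposition group at $\infty$ acts by scalars on each composition factor of $\rho$. Then for \emph{every} $y\in\Z_p$ there is a constant $C$ such that
\[
\Bigl|\,N(\rho,y;R)-\frac{r}{p-1}\sum_{p^i\le R}y_i\,\Bigr|\le C\qquad\text{for all }R\ge0.
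\]
\end{theorem}

The hypothesis is empty when $r=1$.

\begin{corollary}\label{C:main}
Let $L(T,y)$ be the Goss zeta function of $A$, the $L$-function of a character of finite order, the $L$-function of a representation totally split at $\infty$, or the Dedekind--Goss zeta function of a finite extension of $K$ that is abelian or totally split at $\infty$. Then for every $y\in\Z_p$ there is a constant $C$ such that
\begin{itemize}
\item[(i)] every circle $|T|=c$ carries at most $C$ zeros of $L(T,y)$, counted with multiplicity;
\item[(ii)] every zero of $L(T,y)$ has degree at most $C$ over $K_\infty$.
\end{itemize}
\end{corollary}

By \cite[Thm.~1.8]{KMU23}, the same holds for the identity component of the $v$-adic zeta function at a place $v$ of degree one, with $K_v$ in place of $K_\infty$.

\begin{remark}
We do not prove Goss's conjecture in its literal form, which asks for a single zero on large circles. Our constant depends on $y$ and is not effective. We also need the constant field to be $\F_p$ and $\infty$ to be rational, and the $L$-functions of Drinfeld modules of rank at least two are not covered.
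\end{remark}

\subsection{A universal vector and a zero estimate}\label{S:intro3}
Fix $y\in\Z_p\setminus\Z_{\ge0}$, an integer $1\le b\le p-1$ and a finite field $\F\supseteq\F_p$. Put $O:=\F[[\pi]]$, $E:=\F((\pi))$ and $w:=T^{-1}$. For real $R\ge0$, let $\cK_R$ be the completion of $E(w)$ for the valuation
\[
\ord_R\Bigl(\sum c_iw^i\Bigr):=\min_i\,(\ord c_i+iR).
\]
It contains the entire functions of $T$ over $E$, and it contains $O[[w]]$ if $R>0$. With a new variable $z$, set
\[
G:=\prod_{i\ge0}\bigl(1-\pi^{p^i}z^{-1}\bigr)^{y_i}=\sum_{j\ge0}G_jz^{-j},\qquad G_j:=0\ \text{ for }j<0 .
\]
By Proposition \ref{P:xi}, the system
\begin{equation}\label{E:system}
\sum_{m\ge0}G_{pn-m-b}\,f_m=wf_n\qquad(n\ge1)
\end{equation}
has a unique solution $\xi=(\xi_m)_{m\ge0}$ over $\cK_R$ with $\xi_0=1$ and $\ord_R\xi_m\ge m/2$. This vector does not depend on the curve.

A \emph{form of degree $r$} is a formal sum
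\[
P=\sum_{0\le m_1\le\dots\le m_r}c_{m_1\dots m_r}f_{m_1}\cdots f_{m_r},\qquad c_{m_1\dots m_r}\in O[[w]].
\]
The series $P(\xi)$ converges in $\cK_R$ for $R>0$. An index $m$ is \emph{primitive} if $p\nmid m+b$, and a form is primitive if it involves only primitive indices. In Proposition \ref{P:formula} we show that, after harmless normalizations,
\[
L(\rho,T,y)=T^h\Delta(T)^rP(\xi).
\]
Here $h\ge0$, $\Delta$ is an entire function with an explicit Newton polygon, and $P$ is a primitive form of degree $r$. Theorem \ref{T:main} therefore rests on our second result, a quantitative algebraic independence statement for the primitive coordinates of $\xi$.

\begin{theorem}\label{T:zero}
If $P$ is a non-zero primitive form, then $\ord_RP(\xi)=O(R)$ as $R\to\infty$ through the integers.
\end{theorem}

\begin{remark}
The idea of the proof is that the size of $P(\xi)$ does not depend on the uniformizer, while the form $P$ does. Thus one approximate equation for $\xi$ produces infinitely many, one for each substitution $\pi\mapsto\pi+\pi^{k+1}$. These determine all but finitely many coordinates of $\xi$. A Noetherian argument then turns the approximate solutions into exact ones, at values of $w$ where none exist.

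The comparison of a curve with the affine line near $\infty$ in \S\ref{S:trace} is due to Kramer-Miller and Upton \cite{KMU23}. Lemma \ref{L:dom} is a weighted version of the dominant-term estimates of \cite{Wan96,KMU23}. The effect of the uniformizer on the zeros was examined by Goss \cite{Gos08}. Our induction on the degree is modeled on Ritt's use of separants in differential algebra, and the form of Hensel's lemma that we use is Tougeron's.
\end{remark}

The paper is arranged as follows. In \S\ref{S:prelim} we study the system \eqref{E:system}. In \S\ref{S:proof} we prove Theorem \ref{T:zero}. In \S\ref{S:L} we derive the formula for the $L$-function and prove Theorem \ref{T:main}.

\section{Preliminaries and Background}\label{S:prelim}
We keep the notation of \S\ref{S:intro3}. For completely continuous operators, their Fredholm determinants and resolvents, and Riesz theory, we refer to \cite{Ser62}.

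\subsection{The local operator}
List the powers of $p$ in non-decreasing order as $\nu_1\le\nu_2\le\cdots$, with $p^i$ occurring $y_i$ times. The list is infinite. Put $\sigma_j:=\nu_1+\dots+\nu_j$ for $j\ge0$, and $\nu_j:=1$ for $j\le0$. Since $y_i\le p-1$,
\begin{equation}\label{E:nu}
\nu_{j+p-1}\ge p\nu_j>\sigma_j\qquad(j\ge1).
\end{equation}
We have $G=\prod_{j\ge1}(1-\pi^{\nu_j}z^{-1})$. Moreover $\ord G_j=\sigma_j$, because the coefficient of $\pi^{\sigma_j}$ in $G_j$ is $\pm\binom{y_i}{l}$ for some $i$ and some $0\le l\le y_i$.

For a $\pi$-adically complete $O$-algebra $\Lambda$, let $\cR_\Lambda$ be the $\pi$-adic completion of $\Lambda((z))$. We write its elements as $f=\sum_{m\in\Z}f_mz^{-m}$, identify them with their sequences of coefficients, and put $f_+:=\sum_{m\ge1}f_mz^{-m}$. The $\Lambda$-linear Cartier operator on the differentials $f\,dz/z$ is $\cC f:=\sum f_{pm}z^{-m}$. Define
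\[
Uf:=\cC(z^{-b}Gf).
\]
Its matrix is $U_{nm}=G_{pn-m-b}$, so \eqref{E:system} reads $((U-w)f)_+=0$.

Put $J(n):=(p-1)n-b$. For an integer $i\le1$ we define weights by $\omega^i_m:=0$ for $m\le0$ and
\[
\omega^i_m:=\sum_{l=1}^m\bigl(\nu_{J(l)+pi+1}-\tfrac12\bigr)\ \ge\ \frac m2\qquad(m\ge1).
\]
With the weights $\omega^i$, row $n$ of $U$ is dominated by column $n-i$.

\begin{lemma}\label{L:dom}
Let $i\le1$ and $n\ge1$ satisfy $J(n)+i\ge0$. Then for all $m\in\Z$,
\[
\ord U_{nm}+\omega^i_m\ \ge\ \ord U_{n,n-i}+\omega^i_{n-i}+\tfrac12|m-n+i| .
\]
\end{lemma}
\begin{proof}
Call the left side $\phi(m)$, and let $j=pn-m-b+1$. If $j\le0$, then $\phi(m)=\infty$. Otherwise $\phi(m)-\phi(m-1)=\omega^i_m-\omega^i_{m-1}-\nu_j$. For $m\le0$ this is at most $-1$. For $m\ge1$ it equals $\nu_{j+p(m+i-n)}-\nu_j-\frac12$. This is at most $-\frac12$ if $m\le n-i$, and by \eqref{E:nu} it is at least $\frac12$ if $m>n-i$.
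\end{proof}

Over a complete valued extension of $E$, or over the Tate algebra $E\langle w\rangle$, we let $\cB^i$ be the Banach space of sequences $(f_m)_{m\ge0}$ with $\inf_m(\ord f_m-\omega^i_m)>-\infty$.

\subsection{The universal vector}
Let $F$ be a complete valued extension of $E$ and let $w\in F$. By a \emph{solution} we mean a sequence $(f_m)_{m\ge0}$ in $F$ that satisfies \eqref{E:system} and $\liminf(\ord f_m)/m>0$.

Let $U_+:=(U_{nm})_{n,m\ge1}$. For $0<\eta\le1$, the inequality $\sigma_j\ge j$ gives $\ord U_{nm}+\eta m-\eta n\ge\eta J(n)$. Hence $U_+$ is completely continuous on the space $V_\eta$ of sequences $(f_m)_{m\ge1}$ with $\ord f_m-\eta m\to\infty$. Its Fredholm determinant
\[
\Delta(T):=\det(1-TU_+)
\]
is entire and independent of $\eta$.

\begin{proposition}\label{P:xi}
Let $R\ge0$.
\begin{itemize}
\item[(i)] We have $\ord_R\Delta=\sum_{n\ge1}\min(0,\sigma_{J(n)}-R)$.
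\item[(ii)] The solutions over $\cK_R$ form a line, spanned by a vector $\xi$ with $\xi_0=1$ and $\ord_R\xi_m\ge\omega^0_m$. Each $\Delta\xi_m$ is an entire function of $T$, independent of $R$.
\end{itemize}
\end{proposition}
\begin{proof}
We have $\ord_R(w-U_{nn})=\min(R,\sigma_{J(n)})\le\ord U_{nn}$. By Lemma \ref{L:dom} with $i=0$, the right side of
\[
f_n=(w-U_{nn})^{-1}\sum_{m\ne n}U_{nm}f_m\qquad(n\ge1)
\]
is a contraction on the sequences with $f_0=1$ and $\ord_Rf_m\ge\omega^0_m$. Its fixed point is $\xi$. The same estimate shows that a finite truncation of $1-TU_+$ is its diagonal part times a matrix of determinant a $1$-unit. Passing to the limit gives (i).

Since $\Delta\ne0$ in $\cK_R$, the operator $1-TU_+$ is invertible on each $V_\eta$. So a solution is determined by $f_0$, and
\begin{equation}\label{E:xi}
\xi_+=T(1-TU_+)^{-1}u_0,\qquad u_0:=(U_{n0})_{n\ge1}.
\end{equation}
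The last assertion holds because the Fredholm resolvent is entire.
\end{proof}

The slopes $\sigma_{J(n)}$ are distinct. Hence the reciprocal zeros $d_1,d_2,\dots$ of $\Delta$ lie in $E$, and they tend to $0$.

\subsection{Three consequences of dominance}
The first lemma removes the negative indices, analytically in $w$.

\begin{lemma}\label{L:Pi}
There are $\Pi_{nm}\in O\langle w\rangle$ $(n\ge0>m)$ with $\ord_0\Pi_{nm}\ge(n-m)/2$ such that the map
\[
\Pi f:=\sum_{n\ge0}\Bigl(f_n+\sum_{m<0}\Pi_{nm}f_m\Bigr)z^{-n}
\]
satisfies $((U-w)\Pi f)_+=((U-w)f)_+$ for all $f\in\cR_\Lambda$ and all $\pi$-adically complete $O\langle w\rangle$-algebras $\Lambda$.
\end{lemma}
\begin{proof}
Given $(c_n)_{n\ge1}$, we write the equations $((U-w)g)_n=c_n$ for $g=(g_l)_{l\ge0}$ as
\begin{equation}\label{E:sub}
g_{n-1}=U_{n,n-1}^{-1}\Bigl(c_n+wg_n-\sum_{l\ne n-1}U_{nl}g_l\Bigr)\qquad(n\ge1).
\end{equation}
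By \eqref{E:nu}, we have $\omega^1_n-\omega^1_{n-1}\ge\sigma_{J(n)+1}+\frac12=\ord U_{n,n-1}+\frac12$. Together with Lemma \ref{L:dom} for $i=1$, this shows that the linear part of the right side of \eqref{E:sub} has norm less than $1$ on $\cB^1$ over $E\langle w\rangle$. Take $c_n=U_{nm}$ with $m<0$. Lemma \ref{L:dom} gives $\ord(c_n/U_{n,n-1})\ge\omega^1_{n-1}-m/2$. So \eqref{E:sub} is solved by some $g$ with $\ord_0g_n\ge\omega^1_n-m/2$, and we put $\Pi_{nm}:=g_n$.
\end{proof}

\begin{lemma}\label{L:poles}
If $w=d_l$ for some $l$, then there is no solution with $f_0=1$, over any $F$.
\end{lemma}
\begin{proof}
Suppose that $f$ is one, and choose $0<\eta<\frac12$ with $f_+\in V_\eta$. For each $n\ge1$, solving \eqref{E:sub} and setting $w=d_l$ gives $g\in\cB^1$ with $((U-d_l)g)_+=z^{-n}$. Then $g-g_0f$ lies in $V_\eta$, and $U_+-d_l$ maps it to $z^{-n}$. So $U_+-d_l$ has dense image. But $d_l$ is a non-zero eigenvalue of a completely continuous operator, so this image is closed and proper.
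\end{proof}

The third lemma says that, modulo any power of $w$, finitely many coordinates determine $\xi$.

\begin{lemma}\label{L:finite}
For every $e\ge1$ there are integers $M,C\ge0$ and polynomials $c_{ml}\in E[w]$ with $\ord_0c_{ml}\ge m/2-C$ such that
\[
\ord_R\Bigl(\xi_m-\sum_{l=0}^Mc_{ml}\xi_l\Bigr)\ge eR+\frac m2-C\qquad\text{for all }m\ge0,\ R\ge0.
\]
\end{lemma}
\begin{proof}
Let $i'\le0$ and $i=p(i'-2)$. Choose $n_0$ with $J(n_0)+i\ge1$. For $n\ge n_0$,
\[
\xi_{n-i}=U_{n,n-i}^{-1}\Bigl(w\xi_n-\sum_{m\ne n-i}U_{nm}\xi_m\Bigr).
\]
Thus $\xi=Y'\xi+wZ'\xi+D\xi$ with operators defined over $E$. Here $Y'$ is the projection to the coordinates below $n_0-i$, the operator $Z'$ is given by $(Z'f)_{n-i}=f_n/U_{n,n-i}$, and $D$ has norm less than $1$ on $\cB^i$ by Lemma \ref{L:dom}.

The operator $Z'$ is bounded from $\cB^{i'}$ to $\cB^i$. Indeed, $J(n-i)+pi+1=J(n)+i+1$, so \eqref{E:nu} gives
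\[
\sigma_{J(n)+i}+\omega^i_{n-i}\le2\sigma_{J(n)+i+1}+O(1)\le\nu_{J(n)+i+2p-1}+O(1)\le\omega^{i'}_n+O(1).
\]
Now put $i_0=0$ and $i_l=p(i_{l-1}-2)$. Since $\xi\in\cB^0\subseteq\cB^{i_l}$, we may invert $1-D$ and obtain $\xi=Y_l\xi+wZ_l\xi$. Here $Y_l$ has values in $\cB^{i_l}$ and involves finitely many coordinates, and $Z_l:\cB^{i_{l-1}}\to\cB^{i_l}$ is bounded. By substitution,
\[
\xi=\bigl(Y_e+wZ_eY_{e-1}+\dots+w^{e-1}Z_e\cdots Z_2Y_1\bigr)\xi+w^eZ_e\cdots Z_1\xi .
\]
The operators do not depend on $R$, and $\xi$ lies in the unit ball of $\cB^0$. The lemma follows.
\end{proof}

\section{Proof of Theorem \ref{T:zero}}\label{S:proof}
In this section $R$ is a positive integer. Then $\cK_R=\F(w/\pi^R)((\pi))$, so $\ord_R$ takes integer values on $\cK_R^\times$. We first let the changes of uniformizer act on $\xi$, then set up the Noetherian argument, and finally combine the two.

\subsection{Changes of uniformizer}
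For $k\ge1$, let $\gamma=\gamma_k$ be the continuous automorphism of $O[[w]]$ and of $\cK_R$ that is trivial on $\F$ and satisfies
\[
\gamma(\pi)=\pi(1+\pi^k),\qquad\gamma(w)=\varepsilon w,\qquad\varepsilon:=(1+\pi^k)^y .
\]
It multiplies each monomial $\pi^iw^j$ by an element of $1+\pi^kO$. Therefore it is trivial on $O[[w]]/\pi^k$, and
\begin{equation}\label{E:close}
\ord_R(\gamma^{-1}c-c)\ge\ord_Rc+k\qquad(c\in\cK_R).
\end{equation}
On $O[[w]]$ we write $\ord_0$ for the $\pi$-adic valuation.

\begin{proposition}\label{P:sym}
For each $k\ge1$ there is a matrix $\Gamma=(\Gamma_{nm})_{n,m\ge0}$ over $O[[w]]$, independent of $R$, with the following properties.
\begin{itemize}
\item[(i)] $\ord_0(\Gamma_{nm}-\delta_{nm})\ge(k+n-m)/2$.
\item[(ii)] $\Gamma_{n,n+k}\equiv-(n+b)\pmod\pi$.
\item[(iii)] $\Gamma\xi=\mu\,\gamma^{-1}(\xi)$ for some $\mu\in\cK_R$ with $\ord_R(\mu-1)\ge k/2$. Here $\gamma^{-1}$ is applied to each coordinate.
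\end{itemize}
\end{proposition}
\begin{proof}
Let $\Lambda$ be the valuation ring of $\cK_R$. Extend $\gamma$ to an automorphism $\widehat\gamma$ of $\cR_\Lambda$ by $\widehat\gamma(z)=z(1+z^k)$. Then $\widehat\gamma(dz/z)=\jmath\,dz/z$, where $\jmath=(1+(k+1)z^k)/(1+z^k)$. The Cartier operator of $\F_p((z))$ does not depend on the uniformizer, so $\cC(\jmath\,\widehat\gamma f)=\jmath\,\widehat\gamma(\cC f)$.

For $\epsilon_j=\pi^{\nu_j}$ we have $\gamma(\epsilon_j)=\epsilon_j(1+\epsilon_j^k)$. It follows that $\widehat\gamma(z^{-b}G)=g\,z^{-b}G$, where
\[
g(z):=(1+z^k)^{-b}\prod_{j\ge1}\frac{1+z^k+\epsilon_jz^{k-1}+\dots+\epsilon_j^k}{1+z^k}\ \in\ 1+(z,\pi)^kO[[z]].
\]
Since $g(0)=\varepsilon$, the product $u(z):=\prod_{l\ge0}\bigl(g(z^{p^l})/\varepsilon\bigr)$ converges, and $\varepsilon u(z)=g(z)u(z^p)$. Put $\widetilde\gamma f:=u\,\jmath\,\widehat\gamma f$. Then
\[
\varepsilon U\widetilde\gamma f=\cC\bigl(u(z^p)\,\jmath\,\widehat\gamma(z^{-b}Gf)\bigr)=u\,\jmath\,\widehat\gamma(Uf)=\widetilde\gamma Uf .
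\]
Hence $\widetilde\gamma(U-w)=\varepsilon(U-w)\widetilde\gamma$. We define
\[
\Gamma_{nm}:=\gamma^{-1}\bigl((\Pi\widetilde\gamma z^{-m})_n\bigr).
\]

We have $\widetilde\gamma z^{-m}=z^{-m}u\,\jmath\,(1+z^k)^{-m}\in z^{-m}(1+(z,\pi)^k)$. So for $l\in\Z$, the coefficient $(\widetilde\gamma z^{-m})_l$ differs from $\delta_{lm}$ by an element of order at least $\max(0,k+l-m)\ge(k+l-m)/2$. With Lemma \ref{L:Pi}, this proves (i). Modulo $(\pi,z^{k+1})$,
\[
u\,\jmath\,(1+z^k)^{-m}\equiv1+(k-b-m)z^k .
\]
As every $\Pi_{nl}$ is divisible by $\pi$, taking $m=n+k$ proves (ii).

The map $\widetilde\gamma$ preserves the condition $f_+=0$. So $\widetilde\gamma\xi$ satisfies $((U-w)f)_+=0$, and by Lemma \ref{L:Pi} so does $\Pi\widetilde\gamma\xi=\gamma(\Gamma\xi)$. By (i), we have $\ord_R(\Gamma\xi-\xi)_n\ge(k+n)/2$. Thus $\gamma(\Gamma\xi)$ is a solution, hence a multiple of $\xi$. This proves (iii), with $\mu=(\Gamma\xi)_0$.
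\end{proof}

\subsection{Small rings}
Let $\cI$ be an infinite set of positive integers. Let $\OO$ be the product, over $R\in\cI$, of the valuation rings of completed algebraic closures of the fields $\cK_R$. We embed an algebraic closure of $E$ in each of these closures, and we regard $w$ and the $\xi_m$ as elements of $\OO$. Let
\[
\fN:=\{c\in\OO:\ (\ord_Rc)/R\to\infty\text{ as }R\to\infty\}.
\]
We call a subring of $\OO$ \emph{small} if it contains $w/\pi$ and is the image of a $\pi$-adically continuous $O$-algebra homomorphism $O\langle X_1,\dots,X_n\rangle\to\OO$. A small ring is Noetherian and $\pi$-adically complete, and it contains $O[[w]]$. Any finitely many elements of $\OO$ can be adjoined to it, and it remains small when $\cI$ is replaced by an infinite subset.

\begin{lemma}\label{L:small}
Let $\fA$ be small, and let $s\in\fA$ be a non-zero-divisor in $\OO$. Then $\OO\cap s^{-1}\fA$ is contained in a small ring.
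\end{lemma}
\begin{proof}
It is isomorphic to an ideal of $\fA$, so it is a finitely generated $\fA$-module.
\end{proof}

\begin{proposition}\label{P:nosmall}
Let $\varpi$ be a root of $\pi$. There is no small ring $\fA\ni\varpi$ such that $\xi_m\in\varpi^m\fA+\fN$ for all $m$.
\end{proposition}
\begin{proof}
Suppose that there is one. Then $\fB:=(\fA/(\fA\cap\fN))[1/\pi]$ is an affinoid $E$-algebra. The element $w$ is a non-zero-divisor in $\fB$, since it is one in $\OO/\fN$. It is not a unit, since a congruence $wc\equiv\pi^n\pmod\fN$ with $c\in\OO$ would give $n\ge R$ for all large $R\in\cI$.

We claim that $w-d$ is not a unit when $d\in E$ is small enough. Ideals of $\fB$ are closed, so the open mapping theorem gives $c_0>0$ with $\|wx\|\ge c_0\|x\|$ for all $x\in\fB$. If $(w-d)x=1$ and $|d|<c_0$, then $\|x\|\le\|1\|/c_0$. So $\|1-wx\|=|d|\,\|x\|<1$ for $d$ small, and $w$ would be a unit. This proves the claim.

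For large $l$, some maximal ideal of $\fB$ therefore contains $w-d_l$. Its residue field is a finite extension $F$ of $E$, and $\fA$ maps to the valuation ring of $F$. The classes of the $\xi_m$ map to elements $f_m\in F$ with $f_0=1$ and $\ord f_m\ge m\ord\varpi$. Each equation in \eqref{E:system} is a finite sum, so $f$ is a solution with $w=d_l$. This contradicts Lemma \ref{L:poles}.
\end{proof}

\subsection{The zero estimate}
\begin{proof}[Proof of Theorem \ref{T:zero}]
We use induction on the degree $r$ of $P$. The case $r=0$ is clear. Let $r\ge1$, and write $\partial_m$ for the partial derivative in the variable of index $m$.

Suppose first that all $\partial_mP$ vanish. Then $P=\sum_{0\le i,j<p}\pi^iw^jP_{ij}^p$ with primitive forms $P_{ij}$ of degree $r/p$, not all zero. The elements $\pi^iw^j$ are orthogonal over $\cK_R^p$, so
\[
\ord_RP(\xi)=\min_{i,j}\bigl(i+jR+p\ord_RP_{ij}(\xi)\bigr)=O(R).
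\]

Now suppose that some $\partial_mP$ is non-zero, and put $P_n:=(\partial_nP)(\xi)$. By induction there is an integer $c\ge1$ with $\min_n\ord_RP_n\le cR$ for large $R$. Assume that the theorem fails for $P$, and choose $\cI$ so that $P(\xi)\in\fN$. Put $e:=2c+1$. We will shrink $\cI$ several times. To begin with, we may assume that the bound by $cR$ holds on all of $\cI$ and that $P(\xi)\in w^e\OO$.

\smallskip
\emph{Step 1: the dominant index.}
Apply Lemma \ref{L:finite} with $e+1$, discard the $R<C$, and put $\xi'_m:=\sum_lc_{ml}\xi_l$. Then $\pi^{-m/4}(\xi_m-\xi'_m)\in w^e\OO$, and in particular $\pi^{-m/4}\xi'_m\in\OO$. All the elements $\pi^{C-m/4}\xi'_m$ lie in any small ring containing $\pi^{1/4},\xi_0,\dots,\xi_M$. By Lemma \ref{L:small}, there is a small ring $\fA\ni\pi^{1/4}$ with
\begin{equation}\label{E:approx}
\pi^{-m/4}\xi_m\in\fA+w^e\OO\qquad\text{for all }m.
\end{equation}
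Hence each $P_n$ is congruent modulo $w^e\OO$ to an element of $\fA$. Finitely many of these elements generate the ideal generated by all of them. Since $e>c$, the minimum of $\ord_RP_n$ is thus attained at an index bounded independently of $R$. After shrinking $\cI$, the least such index is a fixed $a$. As $\ord_R$ is integer-valued on $\cK_R^\times$, we have
\begin{equation}\label{E:index}
P_n\in P_a\OO\ \text{ for all }n,\qquad P_n\in\pi P_a\OO\ \text{ for }n<a.
\end{equation}
Since $P$ is primitive, $p\nmid a+b$. Put $\eta:=1/(4a+4)$, and choose $\varpi$ with $\varpi^{a+1}=\pi^{1/4}$, so that $\ord\varpi=\eta$.

\smallskip
\emph{Step 2: infinitely many equations.}
For $k\ge1$, take $\gamma$, $\Gamma$ and $\mu$ as in Proposition \ref{P:sym}. Let $P^*$ be obtained by applying $\gamma^{-1}$ to the coefficients of $P$, and put
\[
Q_k(f):=P^*(\Gamma f)-P(f).
\]
By Proposition \ref{P:sym}(i), this is a form of degree $r$, and its coefficient of $f_{m_1}\cdots f_{m_r}$ has $\ord_0$ at least $\max(0,(k-\sum m_i)/2)$. So
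\[
\cE_k(X_0,X_1,X_2,\dots):=\varpi^{-k}Q_k(X_0,\varpi X_1,\varpi^2X_2,\dots)
\]
has coefficients in $O[[w]][\varpi]$, and they tend to $0$. Put $x_m:=\varpi^{-m}\xi_m\in\OO$.

By homogeneity, $Q_k(\xi)=\mu^r\gamma^{-1}(P(\xi))-P(\xi)$. By \eqref{E:close} this lies in $\pi^{k/2}P(\xi)\OO$, and therefore
\begin{equation}\label{E:value}
\cE_k(x)\in P(\xi)\OO .
\end{equation}
In the same way,
\[
(\partial_mQ_k)(\xi)=\mu^{r-1}\sum_n\gamma^{-1}(P_n)\Gamma_{nm}-P_m\equiv\sum_nP_n(\Gamma_{nm}-\delta_{nm})\pmod{\pi^{k/2}P_a\OO}.
\]
We claim that, for all $m\ge0$,
\[
\ord_R\bigl(P_a^{-1}(\partial_mQ_k)(\xi)+(a+b)\delta_{m,k+a}\bigr)\ge\eta\,(k+a+1-m).
\]
For $m>k+a$ this follows from \eqref{E:index}, as the right side is not positive. Let $m\le k+a$. The modulus is harmless, since $k/2\ge\eta(k+a+1)$. After division by $P_a$, Proposition \ref{P:sym} and \eqref{E:index} bound the terms of the sum as follows.
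\begin{itemize}
\item If $n>a$, the order is at least $(k+a+1-m)/2$.
\item If $n<a$, the order is at least $1+\max(0,(k-m)/2)$.
\item If $n=a$ and $m<k+a$, the order is at least $(k+a-m)/2$, which is at least $(k+a+1-m)/4$.
\item If $n=a$ and $m=k+a$, the term is congruent to $-(a+b)$ modulo $\pi$.
\end{itemize}
This proves the claim. In terms of $\cE_k$, it says that
\begin{equation}\label{E:jac}
(\partial_m\cE_k)(x)\in\varpi^aP_a\bigl(-(a+b)\delta_{m,k+a}+\varpi\OO\bigr).
\end{equation}

\smallskip
\emph{Step 3: solving the equations in a small ring.}
Adjoin $\varpi,x_0,\dots,x_a$ to $\fA$. By \eqref{E:approx} there are $x'_m\in\fA$ with $x'_m\equiv x_m\pmod{w^e\OO}$, and we take $x'_m=x_m$ for $m\le a$. Choose $s\in\fA$ congruent to $-(a+b)\varpi^aP_a$ modulo $w^e\OO$. Then $\ord_Rs=\eta a+\ord_RP_a\le cR+\frac14$, so $w^e\in\varpi s^2\OO$. From \eqref{E:value} and \eqref{E:jac} we obtain
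\[
\cE_k(x')=\varpi s^2\alpha_k,\qquad(\partial_m\cE_k)(x')=s(\delta_{m,k+a}+\varpi\beta_{km}),
\]
with $\alpha_k,\beta_{km}\in\OO\cap(\varpi s^2)^{-1}\fA$. By Lemma \ref{L:small} we may enlarge $\fA$ to a small ring containing all $\alpha_k$ and $\beta_{km}$. For fixed $k$, the elements $\varpi s\beta_{km}$ tend to $0$ in $\fA$ as $m\to\infty$. By the Artin--Rees lemma, so do the $\beta_{km}$.

Let $t=(t_m)_{m\ge0}$ be a sequence with $t_m=0$ for $m\le a$. Taylor expansion gives
\begin{gather*}
s^{-2}\cE_k(x'+st)=t_{k+a}-\Phi(t)_{k+a},\\
\Phi(t)_{k+a}:=-\varpi\alpha_k-\varpi\sum_m\beta_{km}t_m-H_k(t).
\end{gather*}
Here $H_k$ has only terms of degree at least $2$, with coefficients in $\fA$ that tend to $0$. So $\Phi$ is a $\varpi$-adic contraction on the sequences $(t_m)_{m>a}$ with entries in $\varpi\fA$. Let $\widetilde t$ be its fixed point.

For each $R$, the map $\Phi$ is also a contraction on the $R$-components of the sequences with entries in $\varpi\OO$. The sequence $t:=(x-x')/s$ has entries in $\varpi\OO$, and by \eqref{E:value} the entries of $t-\Phi(t)$ lie in $s^{-2}P(\xi)\OO$. Hence the entries of $t-\widetilde t$ lie in $s^{-2}P(\xi)\OO\subseteq\fN$. It follows that
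\[
\xi_m\in\varpi^m(x'_m+s\widetilde t_m)+\fN\subseteq\varpi^m\fA+\fN\qquad\text{for all }m.
\]
This contradicts Proposition \ref{P:nosmall}.
\end{proof}

\section{Goss $L$-functions and their zeros}\label{S:L}
We now return to the curve $X$. The $L$-function is multiplicative over composition factors. We may therefore assume that the decomposition group at $\infty$ acts on $\rho$ itself by scalars, and that $\rho$ has values in $\GL_r(\F)$. We may also assume that $S\ne\{\infty\}$.

Let $q$ be the $p$-part of the class number of $A$, and let $\rho^{(q)}$ be the twist of $\rho$ by the $q$-th power map. Then
\[
L(\rho,T,y)^q=L(\rho^{(q)},T^q,qy).
\]
Passing from $(\rho,y,R)$ to $(\rho^{(q)},qy,qR)$ changes neither term in Theorem \ref{T:main}. So we may assume that all $\langle\fa\rangle^y$ lie in $O$.

\subsection{The trace formula}\label{S:trace}
Let $A_S$ be the coordinate ring of $X\setminus S$, and let $\Lambda=O/\pi^e$. By Katz's equivalence \cite[\S4.1]{Kat73}, a representation of $\pi_1(X\setminus S)$ on a free $\Lambda$-module corresponds to a projective $A_S\otimes\Lambda$-module $\mathcal M$ with a Frobenius-semilinear map $\tau$, having the same Euler factors. This is compatible with tensor products and with completion at $\infty$. On $D:=\Hom(\mathcal M,\Omega_{A_S}\otimes\Lambda)$ consider the operator $\mathcal U f:=\cC\circ f\circ\tau$.

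We use Anderson's trace formula in the following form (\cite{And00}, \cite[Ch.~8]{BP09}; see also \cite[\S3]{KMU23}). \emph{If $D$ is the union of finite free direct summands $D_0\subseteq D_1\subseteq\cdots$ over $\Lambda$, with $\mathcal UD_{j+1}\subseteq D_j$, then the Euler product equals $\det(1-T\mathcal U\mid D_0)$.}

By class field theory, $\fp\mapsto\langle\fp\rangle^y$ defines a continuous character of $\pi_1(X\setminus\infty)$. We apply the above to its product with $\rho$. We write $z$ for the uniformizer $\pi$ when it is regarded as a coordinate on the curve. In the next lemma $y\in\Z_{\ge0}$ is allowed, with $G$ and $U$ defined by the same formulas.

\begin{lemma}\label{L:global}
There are $\lambda\in\F^\times$, $1\le b\le p-1$ and a closed $U$-stable submodule $W\subseteq\cR_O^r$ with the following properties.
\begin{itemize}
\item[(i)] The map $f\mapsto f_+$ from $W$ to $(\cR_O^r)_+$ is split surjective, and its kernel $H$ is free of finite rank $h$.
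\item[(ii)] Let $W_M:=\{f\in W:f_m=0\text{ for }m>M\}$. For each $e$ and all large $M$, the module $W_M/\pi^e$ is $U$-stable, and
\[
L(\rho,T/\lambda,y)\equiv\det(1-TU\mid W_M/\pi^e)\pmod{\pi^e}.
\]
\end{itemize}
If $y\in\Z_{\ge0}$, then $L(\rho,T,y)$ is a polynomial.
\end{lemma}
\begin{proof}
The component at $\infty$ of the id\`ele class character attached to $\langle\cdot\rangle^y$ depends only on $K_\infty$, $\pi$ and $y$. So it is the same as for the affine line with coordinate $z^{-1}$ (see \cite[\S2]{KMU23}). On that line it is given by the $\tau$-module with multiplier $(1-\pi z^{-1})^y$, because $\langle\fp\rangle=\prod(1-\pi\alpha)$, the product being over the roots $\alpha$ of $\fp$.

A change of basis by a unit $g$ multiplies the multiplier by $g(z^p)/g(z)$. Now
\[
(1-\pi z^{-1})^y=G\cdot\frac{g(z^p)}{g(z)}\qquad\text{for}\qquad g=\prod_i\prod_{0\le l<i}\bigl(1-\pi^{p^i}z^{-p^l}\bigr)^{y_i}.
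\]
Likewise, every multiplier in $\F((z))^\times$ is equivalent to some $\lambda z^{-b}$ with $\lambda\in\F^\times$ and $1\le b\le p-1$. Since $\rho$ is scalar at $\infty$, the completion of $D$ there is $\cR_\Lambda^r\,dz/z$, with $\mathcal U=\lambda U$, compatibly in $e$.

The $\tau$-module of $\langle\cdot\rangle^y$ extends over $A$. Extend the module underlying that of $\rho$ to any projective $A\otimes\F$-module. Let $W$ be the limit over $e$ of the elements of $D$ with poles of order at most $n$ along $S\setminus\infty$. For $n$ large, independently of $e$, the operator $\mathcal U$ preserves this bound and lowers every higher pole order. For $n$ large, Riemann--Roch also shows that $f\mapsto f_+$ is surjective modulo $\pi$, with finite kernel. Both modules are flat over each $O/\pi^e$, so (i) follows.

Modulo $\pi^e$, the series $G$ is a polynomial in $z^{-1}$. So $U$ maps $W_{M+1}$ into $W_M$ for large $M$. Filtering $D$ by the pole orders along $S$, we obtain (ii) from the trace formula. If $y\in\Z_{\ge0}$, then $G$ is a polynomial and one $M$ serves for all $e$.
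\end{proof}

Theorem \ref{T:main} is trivial when $y\in\Z_{\ge0}$, since both of its terms are then bounded. From now on $y\notin\Z_{\ge0}$, and $L(T):=L(\rho,T/\lambda,y)$.

\subsection{The $L$-function as a form in the universal vector}
\begin{proposition}\label{P:formula}
There is a non-zero primitive form $P$ of degree $r$ such that
\[
L(T)=T^h\Delta(T)^rP(\xi)\qquad\text{in }\cK_R,\text{ for all }R>0.
\]
\end{proposition}
\begin{proof}
Split $W=H\oplus(\cR_O^r)_+$ as in Lemma \ref{L:global}(i), write $f=(f_H,f_+)$, and extend scalars to $O\langle w\rangle$. We let $\Pi$ and $U_+$ act on each of the $r$ components, and we regard $u_0$ and $\xi_+$ as maps from $r$-tuples of scalars to $r$-tuples of sequences. Put
\[
\iota(f):=(f_H,(\Pi f)_+).
\]
By Lemma \ref{L:Pi}, the map $\iota-1$ is divisible by $\pi$, and modulo $\pi^e$ its image lies in $W_{2e}$. So $\iota$ is invertible and has a determinant in $O\langle w\rangle^\times$. Write the map $f\mapsto(\Pi\iota^{-1}f)_0$ as a row $(\kappa',\kappa'')$ according to the splitting. Lemma \ref{L:Pi} gives
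\[
((w-U)f)_+=(w-U_+)(\Pi f)_+-u_0(\Pi f)_0 .
\]
Hence there are matrices $\mathsf A$ and $\mathsf B$ over $O\langle w\rangle$ with
\[
(w-U)\iota^{-1}=\begin{pmatrix}\mathsf A&\mathsf B\\-u_0\kappa'&w-U_+-u_0\kappa''\end{pmatrix}.
\]

We restrict to $W_M/\pi^e$ with $M$ large and compute in $(O/\pi^e)((T))$. There $w-U_+$ is invertible, and $(w-U_+)^{-1}u_0=\xi_+$ is given by \eqref{E:xi}. Factor $w-U_+$ out of the second row, and apply the identity $\det(1+YZ)=\det(1+ZY)$ with $Y=\mathrm{diag}(1_H,\xi_+)$. This gives
\[
w^hL=\Delta^r\,\det(\iota)\,\det\begin{pmatrix}\mathsf A&\mathsf B\xi_+\\-\kappa'&\xi_0-\kappa''\xi_+\end{pmatrix}.
\]
The last matrix has size $h+r$. Its first $h$ columns do not involve $\xi$, and its last $r$ columns are linear in $\xi$. So there is a form $P^\circ$ of degree $r$ over $O\langle w\rangle$, independent of $e$, such that $w^hL=P^\circ(\Delta\xi)$ modulo every power of $\pi$. By Proposition \ref{P:xi}, the right side converges as a Laurent series in $T$ for every $\ord_R$ with $R\ge0$. Thus the identity holds coefficientwise, and hence in each $\cK_R$.

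It remains to remove the indices $pn-b$, which are exactly the non-primitive ones. Since $G_0=1$, the system \eqref{E:system} reads
\[
\xi_{pn-b}=w\xi_n-\sum_{j=1}^{pn-b}G_j\,\xi_{pn-b-j}.
\]
All coefficients on the right lie in $(\pi,w)$. Repeated substitution therefore gives $\xi_m=\sum_lc_{ml}\xi_l$, with $c_{ml}\in O[[w]]$ and $l\le m$ primitive. Modulo $(\pi,w)^e$, at most $e$ substitutions matter, and each replaces an index $m$ by indices at least $m/p-e$. So for fixed $l$, the $c_{ml}$ tend to $0$ in the $(\pi,w)$-adic topology as $m\to\infty$. We may thus substitute these expressions into $P^\circ$, and we obtain a primitive form $P$ with $P(\xi)=P^\circ(\xi)$. It is non-zero because $L(0)=1$.
\end{proof}

\subsection{Counting the zeros}
\begin{proof}[Proof of Theorem \ref{T:main}]
Write $N(R)=N(\rho,y;R)$ and $N_0(R):=\#\{n\ge1:\sigma_{J(n)}\le R\}$. Both $L$ and $\Delta$ lie in $1+TO[[T]]$, so the theory of Newton polygons and Proposition \ref{P:xi}(i) give
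\[
-\ord_RL=\int_0^RN(v)\,dv,\qquad-\ord_R\Delta=\int_0^RN_0(v)\,dv .
\]
We have $0\le\ord_RP(\xi)=O(R)$ by Theorem \ref{T:zero}. So Proposition \ref{P:formula} yields
\[
\int_0^RN=r\int_0^RN_0+O(R)
\]
for positive integers $R$.

By \eqref{E:nu}, we have $\sigma_{J(n+1)}>2\sigma_{J(n)}$. Hence $N_0(2R)\le N_0(R)+1$ and $\int_0^RN_0\ge R\,(N_0(R)-2)$. Since $N$ is non-decreasing,
\[
rRN_0(R)-O(R)\le\int_0^RN\le RN(R)\le\int_R^{2R}N\le rRN_0(R)+O(R).
\]
Thus $N(R)=rN_0(R)+O(1)$, first for positive integers and then, by monotonicity, for all $R\ge0$.

Finally, let $\ell:=\sum_{p^i\le R}y_i=\#\{j\ge1:\nu_j\le R\}$. If $j>\ell$, then $\sigma_j>R$. If $0\le j\le\ell-p+1$, then $\sigma_j\le R$ by \eqref{E:nu}. So $N_0(R)=\ell/(p-1)+O(1)$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
Up to finitely many Euler factors, the zeta function of a finite separable extension is the $L$-function of its permutation representation over $\overline\F_p$. If the extension is abelian, the composition factors are characters. If it is totally split at $\infty$, the decomposition group acts trivially. So Theorem \ref{T:main} applies in all cases.

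The jumps of its main term are at most $r$, so the jumps of $N(\rho,y;R)$ are bounded. This is (i). The coefficients of $L(T,y)$ lie in a fixed finite extension of $K_\infty$. By Weierstrass preparation, the zeros on one circle are the roots of a polynomial over this field, and its degree is bounded by (i). This proves (ii).
\end{proof}

\begin{thebibliography}{KMU23}

\bibitem[And00]{And00} G.~W. Anderson, \emph{An elementary approach to $L$-functions mod $p$}, J. Number Theory \textbf{80} (2000), 291--303.

\bibitem[B\"oc13]{Boc13} G. B\"ockle, \emph{The distribution of the zeros of the Goss zeta-function for $A=\F_2[x,y]/(y^2+y+x^3+x+1)$}, Math. Z. \textbf{275} (2013), 835--861.

\bibitem[BP09]{BP09} G. B\"ockle and R. Pink, \emph{Cohomological theory of crystals over function fields}, EMS Tracts in Mathematics \textbf{9}, European Mathematical Society, 2009.

\bibitem[DV96]{DV96} J. Diaz-Vargas, \emph{Riemann hypothesis for $\F_p[T]$}, J. Number Theory \textbf{59} (1996), 313--318.

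\bibitem[GG26]{GG26} O. Gezmi\c{s} and N. Green, \emph{Mellin transform formulas for Anderson modules and hints of modularity}, arXiv preprint, 2026.

\bibitem[Gos96]{Gos96} D. Goss, \emph{Basic structures of function field arithmetic}, Springer, 1996.

\bibitem[Gos00]{Gos00} D. Goss, \emph{A Riemann hypothesis for characteristic $p$ $L$-functions}, J. Number Theory \textbf{82} (2000), 299--322.

\bibitem[Gos08]{Gos08} D. Goss, \emph{$\zeta$-phenomenology}, arXiv:0806.3463.

\bibitem[Kat73]{Kat73} N.~M. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, in: Modular functions of one variable III, Lecture Notes in Math. \textbf{350}, Springer, 1973, 69--190.

\bibitem[KMU23]{KMU23} J. Kramer-Miller and J. Upton, \emph{Zeros of the Goss zeta function}, arXiv:2312.01264.

\bibitem[Ser62]{Ser62} J.-P. Serre, \emph{Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques}, Publ. Math. IH\'ES \textbf{12} (1962), 69--85.

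\bibitem[She98]{She98} J.~T. Sheats, \emph{The Riemann hypothesis for the Goss zeta function for $\F_q[T]$}, J. Number Theory \textbf{71} (1998), 121--157.

\bibitem[Wan96]{Wan96} D. Wan, \emph{On the Riemann hypothesis for the characteristic $p$ zeta function}, J. Number Theory \textbf{58} (1996), 196--212.

\end{thebibliography}

\end{document}
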